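# Galois representations for mod $p$ cohomology beyond CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture going back to Grunewald and Ash attaches a Galois representation to every Hecke eigenclass in the mod $p$ cohomology of $\mathrm{GL}_n$ over a number field. Scholze proved it for totally real and CM fields. We prove it, for all $n$, for every field obtained from such a field by repeatedly adjoining $p$-th roots. Examples are all pure cubic fields for $p=3$ and all towers of quadratic extensions of $\mathbf Q$ for $p=2$. We also construct determinants valued in mod $p$ Hecke algebras, and we treat inner forms of $p$-power index. The proof applies Smith theory to an inner automorphism in order to pass to a smaller field, and then inverts the resulting automorphic induction on the Galois side.

## 1. Introduction

Fix a prime $p$ and put $k=\overline{\mathbf F}_p$. Let $E$ be a number field. Let $S$ be a finite set of rational primes containing $p$ and the primes ramified in $E$. We write $w\nmid S$ for a finite place lying over no prime of $S$. The group $G_{E,S}$ is the Galois group of the maximal extension of $E$ unramified at all such places.

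An *$S$-level* is a compact open subgroup $K=K_SK^S$ of $\mathrm{GL}_n(\mathbf A_E^\infty)$ such that $K^S=\prod_{w\nmid S}K_w$ with each $K_w$ maximal compact. Put
$$X_K=\mathrm{GL}_n(E)\backslash\big(\mathrm{GL}_n(E\otimes\mathbf R)/\mathbf R_{>0}K_\infty\times \mathrm{GL}_n(\mathbf A_E^\infty)/K\big),$$
where $K_\infty$ is maximal compact. We call $K$ *neat* if $\mathrm{GL}_n(E)$ acts freely here. For other $K$, cohomology means orbifold cohomology.

A *weight* is a smooth representation $M$ of $K_S$ on a finite-dimensional $k$-vector space. The spherical Hecke algebra
$$\mathbb T^S=k[T_{w,1},\dots,T_{w,n},T_{w,n}^{-1}:w\nmid S]$$
acts on $H^*(X_K,M)$. Here $T_{w,i}$ is the double coset of $\mathrm{diag}(\varpi_w,\dots,\varpi_w,1,\dots,1)$, with $i$ entries $\varpi_w$. With $q_w$ the size of the residue field, set
$$P_w(X)=\sum_{i=0}^n(-1)^iq_w^{i(i-1)/2}\,T_{w,i}X^i .$$
An *eigensystem* is a $k$-algebra map $\theta:\mathbb T^S\to k$. It *occurs* in a module if it has a nonzero eigenvector there.

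**Conjecture** ([A1] over $\mathbf Q$; [Sch, Conjecture I.2] in general). *If $\theta$ occurs in $H^*(X_K,k)$, there is a continuous semisimple $\rho_\theta:G_E\to \mathrm{GL}_n(k)$ such that, for almost all $w$,*
$$\det(1-X\rho_\theta(\mathrm{Frob}_w))=\theta(P_w)(X).\tag{1.1}$$

### Previous results

The case $n=1$ is class field theory. Scholze [Sch] proved the conjecture for totally real and CM fields, following the characteristic zero construction of Harris–Lan–Taylor–Thorne [HLTT]. He also obtained determinants valued in Hecke algebras, modulo nilpotent ideals of bounded exponent.

Later refinements concern the nilpotent ideal (Newton–Thorne [NT]), complex conjugation (Caraiani–Le Hung [CL]) and ramified places (recently Hevesi [H]). All of this work assumes that the field is totally real or CM, because it finds $X_K$ in the boundary of a Shimura variety. To my knowledge, for $n\ge2$ the conjecture was not known for any pair $(E,p)$ with $E$ neither totally real nor CM.

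### New results

Call $E$ **$p$-radical** if there is a tower $F_0\subset F_1\subset\dots\subset F_r=E$ in which $F_0$ is totally real or CM and $F_{i+1}=F_i(\alpha_i)$ with $\alpha_i^p\in F_i$. Examples are:

- for $p=2$, every quadratic extension of a totally real or CM field, and every number field of ruler-and-compass constructible numbers;
- for $p=3$, every pure cubic field;
- for any $p$, the fields $\mathbf Q(a^{1/p^r})$ with $a\in\mathbf Q$, and every Galois $p$-extension of a CM field containing $\zeta_p$.

**Theorem A.** *Let $E$ be $p$-radical, $n\geq1$, $K$ an $S$-level and $M$ a weight. If $\theta$ occurs in $H^*(X_K,M)$, there is a continuous semisimple $\rho_\theta:G_{E,S}\to\mathrm{GL}_n(k)$ satisfying (1.1) for every $w\nmid S$. If $p$ is odd and $c$ is a complex conjugation at a real place of $E$, the multiplicities of $+1$ and $-1$ in $\rho_\theta(c)$ differ by at most one.*

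**Theorem B.** *Let $E$ be $p$-radical. There is an integer $\delta$, depending only on $n$ and $[E:\mathbf Q]$, with the following property. Let $K$ be a neat $S$-level, $M$ a weight, and $A$ the image of $\mathbb T^S$ in $\mathrm{End}\,H^*(X_K,M)$. Then there are an ideal $J\subset A$ with $J^\delta=0$ and a continuous $n$-dimensional determinant $D$ of $G_{E,S}$ over $A/J$ such that*
$$D(1-X\,\mathrm{Frob}_w)=P_w(X)\qquad\text{for all }w\nmid S .$$

At a maximal ideal $\mathfrak m$ with irreducible residual representation, $D$ comes from a representation into $\mathrm{GL}_n(A_{\mathfrak m}/JA_{\mathfrak m})$, by [Ch, Theorem B].

**Theorem C.** *Let $E$ be $p$-radical. Let $C$ be a central simple $E$-algebra of degree $n$ whose index is a power of $p$, and suppose that $C$ splits at all $w\nmid S$. Then the existence statement of Theorem A holds with $C^\times$ in place of $\mathrm{GL}_n$.*

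For $p=2$ this covers all quaternion algebras over $E$. In particular it covers the closed congruence hyperbolic $3$-manifolds attached to quaternion algebras over imaginary quadratic fields.

**Scope.** We use Scholze's theorem over $F_0$, and for Theorem C over composita of $F_0$ with abelian fields. That theorem is unconditional for CM fields containing an imaginary quadratic field. Otherwise it relies, as does [CL], on the endoscopic classification for classical groups; see [Sch, Theorem I.3 and Remark V.4.6]. Our results inherit exactly this dependence. The method ties $p$ to the field and works only in characteristic $p$. It gives neither the conjecture for all pairs $(E,p)$ nor $p$-adic representations.

### Method

The key idea is the one behind Feng's cyclic base change [F]. If $\sigma$ is an automorphism of order $p$ of a group $G$, equivariant localization transfers mod $p$ eigensystems from $G^\sigma$ to $G$. For locally symmetric spaces this is due to Treumann–Venkatesh [TV], with an earlier instance by Ash [A2].

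In base change, $\sigma$ is a Galois automorphism and the field grows. We take instead $E=F(\alpha)$ with $\alpha^p\in F$, and let $\sigma$ be conjugation by $\alpha$ on $\mathrm{GL}_F(E^n)$. The fixed group is $\mathrm{GL}_n(E)$, so the transfer goes to the *smaller* field $F$. In §4 we show that it is automorphic induction.

This produces Galois representations that ought to be $\mathrm{Ind}_E^F(\rho\otimes\chi)$, for varying characters $\chi$, before $\rho$ is known to exist. Theorem 5.1 reconstructs $\rho$ from them, over non-reduced rings and at places of every residue degree. Twisting to separate constituents is borrowed from [HLTT] and [Sch, §V.3]. Our argument differs from theirs because the constituents here are permuted by $G_F$.

## 2. Preliminaries

### Locally symmetric spaces

Let $B$ be a central simple algebra over a number field, and put $\hat B=B\otimes_{\mathbf Q}\mathbf A^\infty$. Choose a positive involution $*$ of $B_{\mathbf R}$. Let $\mathcal D_B$ be the cone of positive definite self-adjoint elements modulo $\mathbf R_{>0}$, with $g$ acting by $x\mapsto gxg^*$. Then $\mathcal D_B=B_{\mathbf R}^\times/\mathbf R_{>0}K_\infty$. Put
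$$X_K=B^\times\backslash(\mathcal D_B\times\hat B^\times/K).$$

We always assume that $B$ splits at the places not above $S$. Then $S$-levels, the Hecke algebra $\mathbb T^S_B$ and the polynomials $P_v$ are defined as in §1. Conjugating $K$ in $\hat B^\times$ does not change the Hecke modules. Stabilizers in $B^\times$ are finite, so any level contained in a principal congruence subgroup of level $p^2$ is neat.

Let $W$ be a compact $K^S$-bi-invariant subset of the prime-to-$S$ group $\hat B^{S,\times}$. Its characteristic function acts on cohomology by $\pi_{1*}\pi_2^*$, where $\pi_1,\pi_2$ are the two projections to $X_K$ from
$$Y_W=B^\times\backslash\{(x,gK,g'K):g^{-1}g'\in K_SW\}.$$
For neat $K$ they are finite coverings.

For neat $K$, let $\mathfrak a_K\subset\mathbb T_B^S$ be the annihilator of $H^*(X_K,k)$. This cohomology is finite-dimensional by Borel–Serre. Hence $\theta$ occurs in it if and only if $\theta(\mathfrak a_K)=0$.

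**Lemma 2.1.** *Let $K$ be an $S$-level and $M$ a weight. Let $S'\supset S$, and let $K'\subset K$ be a neat $S'$-level that is normal in $K$ and acts trivially on $M$. Then $\mathfrak a_{K'}^{\,\dim\mathcal D_B+1}\subset\mathbb T_B^{S'}$ kills $H^*(X_K,M)$.*

*Proof.* The spectral sequence $H^i(K/K',H^j(X_{K'},k)\otimes M)\Rightarrow H^{i+j}(X_K,M)$ is $\mathbb T_B^{S'}$-equivariant. It has at most $\dim\mathcal D_B+1$ nonzero rows, and each is killed by $\mathfrak a_{K'}$. ∎

### Determinants

An $m$-dimensional determinant of a group $\Gamma$ over a commutative ring $A$ is a multiplicative polynomial law $D:A[\Gamma]\to A$, homogeneous of degree $m$. We use the following facts from [Ch, §§1–2].

- **(D1)** $D(1+xy)=D(1+yx)$.
- **(D2)** By Amitsur's formula, $D(\sum t_ig_i)$ is a universal integer polynomial in the $t_i$ and the coefficients of the $D(1-Xg)$, where $g$ runs over words in the $g_i$. So $D$ is determined by the function $g\mapsto D(1-Xg)$. It is defined over any subring containing these coefficients, and it factors through any quotient of $\Gamma$ through which this function factors.
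- **(D3)** $D$ factors through the algebra $R=A[\Gamma]/\ker D$. Every $x\in R$ is a root of its characteristic polynomial $D(Y-x)$.
- **(D4)** If $A$ is local and $e\in R$ is idempotent, then $x\mapsto D(x+1-e)$ is a determinant on $eRe$, of some dimension $r(e)\geq 0$.
- **(D5)** Determinants over $k$ correspond bijectively to isomorphism classes of semisimple representations.

Our coefficient rings are discrete. All determinants of Galois groups are continuous, meaning that they factor through a finite Galois group.

### The input from Shimura varieties

Say that a number field $F$ has **property (R)** if, for every $n$, the conclusion of Theorem B holds over $F$ with some exponent $\delta(F,n)$ independent of $S$, $K$ and $M$.

**Theorem 2.2** ([Sch, Theorem V.4.1]). *Totally real and CM fields have property (R), with $\delta(F,n)$ depending only on $n$ and $[F:\mathbf Q]$.*

Scholze treats one cohomological degree at a time, and the degrees combine by (D2) and Chebotarev's theorem. Lemma 2.1 reduces general weights and neat levels to constant coefficients and small levels. Our normalization, with geometric Frobenius, is that of [NT, Theorem 1.1]. The other usual normalizations differ from it by a dual or a cyclotomic twist.

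## 3. Smith theory

Let $\sigma$ be an automorphism of order $p$ of the $\mathbf Q$-algebra $B$. Assume that $\sigma$ commutes with $*$ and that $C=B^\sigma$ is simple. Then $\mathcal D_B^\sigma=\mathcal D_C$, because $\sigma x=\lambda x$ with $\lambda>0$ forces $\lambda=1$.

Let $K$ be a $\sigma$-stable neat $S$-level for $B$ such that $U=K^\sigma$ is an $S$-level for $C$. Assume that
$$(\hat B^{S,\times}/K^S)^\sigma=\hat C^{S,\times}/U^S.\tag{3.1}$$
Restriction of functions then gives the *Brauer homomorphism*
$$\mathrm{Br}:(\mathbb T^S_B)^\sigma\to\mathbb T^S_C$$
of [TV, §4] and [F, §6.3]. It is multiplicative because, in a convolution sum, the cosets not fixed by $\sigma$ contribute in groups of $p$ equal terms.

The next proposition is a quantitative form of the first main theorem of [TV]. We prove it because our groups are not semisimple and we need the exponent.

**Proposition 3.1.** *Let $m=\dim X_K$. Then $\mathrm{Br}(\mathfrak a_K^\sigma)^{m+1}\subset\mathfrak a_U$.*

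*Proof.* **The fixed locus.** Put $\tilde X_B=\mathcal D_B\times\hat B^\times/K$ and $\tilde X_C=\mathcal D_C\times\hat C^\times/U$. The second space is a union of components of $\tilde X_B^\sigma$. If $\gamma\in B^\times$ carries one point of $\tilde X_C$ to another, so does $\sigma(\gamma)$, and freeness gives $\gamma\in C^\times$. So $X_U\to X_K^\sigma$ is injective. It is a local homeomorphism because $\tilde X_B\to X_K$ is an equivariant covering.

A path in $X_K^\sigma$ starting in $X_U$ lifts to a path starting in $\tilde X_C$. By uniqueness of lifts, the lift is fixed by $\sigma$, so it stays in $\tilde X_C$. Thus $X_U$ is a union of components of the manifold $X_K^\sigma$.

**Localization.** Write $H^*_\sigma$ for Borel equivariant cohomology with coefficients in $k$. For $j>m$ we have $H^j_\sigma(X_K,X_K^\sigma)=H^j(X_K/\sigma,X_K^\sigma)=0$. Therefore the restriction map
$$\mathrm{res}:H^*_\sigma(X_K)\to H^*_\sigma(X_U)=H^*(X_U,k)\otimes H^*(\langle\sigma\rangle,k)$$
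is surjective in degree $m$. In that degree its target is $\bigoplus_iH^i(X_U,k)$.

**Hecke operators.** The algebra $(\mathbb T_B^S)^\sigma$ is spanned by characteristic functions $t$ of $\sigma$-stable sets $W$. The correspondence $Y_W$ is then equivariant, so $t$ acts on $H^*_\sigma(X_K)$.

Over $X_U$, the automorphism $\sigma$ is a deck transformation of the finite covering $\pi_1$. So $\pi_1^{-1}(X_U)$ is the disjoint union of two open and closed pieces, one fixed and one free. The fibre of $\pi_1$ is equivariantly $W/K^S$. By (3.1), the fixed piece is the Hecke correspondence of $W\cap\hat C^{S,\times}$.

Let $u$ generate $H^2(\langle\sigma\rangle,k)$. A power of $u$ kills the equivariant cohomology of the free piece, whereas $u$ acts injectively on $H^*_\sigma(X_U)$. By the projection formula, the transfer from the free piece is zero. Hence
$$\mathrm{res}\circ t=(\mathrm{Br}(t)\otimes1)\circ\mathrm{res}.$$

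**Conclusion.** Pullback and transfer are $\sigma$-equivariant maps of singular cochain complexes. So $t$ acts on the spectral sequence $H^i(\langle\sigma\rangle,H^j(X_K,k))\Rightarrow H_\sigma^{i+j}(X_K)$, which has at most $m+1$ rows. Any composite of $m+1$ elements of $\mathfrak a_K^\sigma$ therefore kills $H^m_\sigma(X_K)$. The product of their Brauer images then kills $H^*(X_U,k)$. ∎

## 4. Automorphic induction along a radical extension

Let $F$ be any number field, and let $E=F(\alpha)$ with $\alpha^p=a\in F$ and $d=[E:F]>1$. Put $B=\mathrm{End}_F(E^n)\cong M_{nd}(F)$, and let $\sigma$ be conjugation by $\alpha$. It has order $p$, and $C=B^\sigma=M_n(E)$.

Let $*$ be the adjoint for the inner product $\mathrm{Tr}_{E_{\mathbf R}/\mathbf R}\sum x_i\bar y_i$. Then $\alpha^*=\bar\alpha$. The element $\alpha\bar\alpha$ is the positive $p$-th root of $a\bar a$, so it lies in the centre $F_{\mathbf R}$. Hence $\sigma$ commutes with $*$.

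Let $S$ contain $p$ and the primes ramified in $E$. For a place $v\nmid S$ of $F$, put $\mathcal O_{E,v}=\prod_{w\mid v}\mathcal O_w$. Let $K_v\subset B_v^\times$ be the stabilizer of the lattice $\Lambda=\mathcal O_{E,v}^n$. Write $k_v,k_w$ for residue fields and $f_w=[k_w:k_v]$.

**Lemma 4.1.** *For $v\nmid S$, the automorphism $\sigma$ preserves $K_v$ and each of its double cosets, and $(B_v^\times/K_v)^\sigma=C_v^\times/K_v^\sigma$. Moreover*
$$\mathrm{Br}(P_v)(X)=\prod_{w\mid v}P_w(X^{f_w}).\tag{4.1}$$

*Proof.* Since $v$ is unramified in $E$, the valuation $w(\alpha)=v(a)/p$ is an integer independent of $w\mid v$. Hence $\alpha=\varpi_v^j\beta$ with $\beta\in\mathcal O_{E,v}^\times\subset K_v$. This proves the first assertion.

Put $b=\beta^p\in\mathcal O_v^\times$. The order $\mathcal O_v[\beta]$ is a torsion-free quotient of the étale algebra $\mathcal O_v[x]/(x^p-b)$. It is therefore normal, so it equals $\mathcal O_{E,v}$. Now $B_v^\times/K_v$ is the set of $\mathcal O_v$-lattices, on which $\sigma$ acts through $\beta$. The fixed lattices are the $\mathcal O_{E,v}$-lattices, which proves the second assertion.

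The operator $T_{v,i}$ corresponds to the sublattices $\Lambda'\subset\Lambda$ with $\Lambda/\Lambda'\cong k_v^i$. If $\Lambda'$ is an $\mathcal O_{E,v}$-lattice, this quotient has the form $\bigoplus_w k_w^{i_w}$. So
$$\mathrm{Br}(T_{v,i})=\sum_{\sum f_wi_w=i}\ \prod_{w\mid v}T_{w,i_w}.$$
Put $c_i(q)=\prod_{j=0}^{i-1}(-q^j)\in\mathbf F_p$ and $q=q_v$. It remains to show that $c_i(q)=\prod_w c_{i_w}(q^{f_w})$ whenever $i=\sum f_wi_w$.

Suppose $q\equiv1\pmod p$. Then each $f_w$ is $1$ or $p$, and both sides equal $(-1)^{\sum i_w}$ in $\mathbf F_p$.

Suppose instead that $q$ has order $f>1$ modulo $p$. Then $b$ is a $p$-th power in $k_v$, so $\prod k_w$ is a quotient of $k_v[x]/(x^p-1)$. Thus at most one $w$ has $f_w=1$, and all the others have $f_w=f$. Setting $Y=0$ in $\prod_{j=0}^{f-1}(Y-q^j)=Y^f-1$ gives $c_{i+f}(q)=-c_i(q)$. Since $c_j(q^f)=(-1)^j$, the identity follows. ∎

For a continuous character $\chi:G_E\to k^\times$, let $S_\chi$ be the union of $S$ and the primes below the places where $\chi$ ramifies.

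**Proposition 4.2.** *Suppose $F$ has property (R). There is an integer $\delta_1$, depending only on $n$, $[E:\mathbf Q]$ and $\delta(F,nd)$, with the following property.*

*Let $U$ be a neat $S$-level for $\mathrm{GL}_n/E$, $M$ a weight, and $A$ the image of $\mathbb T_C^S$ in $\mathrm{End}\,H^*(X_U,M)$. For each $\chi$ of odd order there are an ideal $I_\chi\subset A$ with $I_\chi^{\delta_1}=0$ and an $nd$-dimensional determinant $D_\chi$ of $G_{F,S_\chi}$ over $A/I_\chi$ such that*
$$D_\chi(1-X\,\mathrm{Frob}_v)=\prod_{w\mid v}P_w\big(\chi(\mathrm{Frob}_w)X^{f_w}\big)\qquad(v\nmid S_\chi).\tag{4.2}$$
*Also, if $\theta$ occurs in $H^*(X_U,M)$, then $\theta\circ\mathrm{Br}$ occurs in $H^*(X_K,k)$ for some neat $S$-level $K$ of $\mathrm{GL}_{nd}/F$.*

*Proof.* After conjugation we may assume $U\subset\mathrm{GL}_n(\hat{\mathcal O}_E)$. As $\chi$ has odd order, it corresponds to a character $\psi$ of $E^\times\backslash(\mathbf A_E^\infty)^\times$ with $\psi(\varpi_w)=\chi(\mathrm{Frob}_w)$ for $w\nmid S_\chi$.

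Choose a multiple $h$ of $p^2$, with all prime factors in $S_\chi$, such that the principal congruence subgroup $U'$ of level $h$ lies in $U$, acts trivially on $M$, and is killed by $\psi\circ\det$. Let $K(h)$ be the group of $\hat{\mathcal O}_F$-linear automorphisms of $\hat{\mathcal O}_E^n$ congruent to $1$ modulo $h$. Then $K=\bigcap_i\sigma^iK(h)$ is a $\sigma$-stable neat $S_\chi$-level with $K^\sigma=U'$. By Lemma 4.1, condition (3.1) holds and $\sigma$ acts trivially on $\mathbb T_B^{S_\chi}$.

Let $\mathrm{tw}$ be the automorphism $T_{w,i}\mapsto\psi(\varpi_w)^iT_{w,i}$ of $\mathbb T_C^{S_\chi}$. The function $\Psi=\psi\circ\det$ on $X_{U'}$ is locally constant and invertible, and $t(\Psi y)=\Psi\cdot\mathrm{tw}(t)y$ for every cohomology class $y$. So $\mathrm{tw}$ preserves $\mathfrak a_{U'}$. Consider
$$\varphi:\mathbb T_B^{S_\chi}\xrightarrow{\ \mathrm{Br}\ }\mathbb T_C^{S_\chi}\xrightarrow{\ \mathrm{tw}\ }\mathbb T_C^{S_\chi}\longrightarrow A .$$
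Proposition 3.1 and Lemma 2.1 give $\varphi(\mathfrak a_K)^e=0$, where $e=(\dim\mathcal D_B+1)(\dim\mathcal D_C+1)$. The case $\chi=1$ proves the last assertion of the proposition.

Property (R) gives an ideal $\mathfrak b\supset\mathfrak a_K$ with $\mathfrak b^{\delta(F,nd)}\subset\mathfrak a_K$, and a determinant over $\mathbb T_B^{S_\chi}/\mathfrak b$ whose Frobenius polynomials are the $P_v$. Put $I_\chi=\varphi(\mathfrak b)A$ and $\delta_1=e\,\delta(F,nd)$, and push this determinant forward along $\varphi$. Formula (4.2) follows from (4.1). ∎

## 5. Inverting induction

This section is purely Galois-theoretic, and the extension in it is arbitrary.

**Theorem 5.1.** *Let $E/F$ be an extension of number fields of degree $d$, and let $S$ contain the primes ramified in $E$. Let $A$ be a finite-dimensional commutative $k$-algebra and $A_0\subset A$ a finite subring. For each place $w\nmid S$ of $E$, let $P_w\in1+XA_0[X]$ have degree $n$ and unit leading coefficient.*

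*Suppose that for every $\chi:G_E\to k^\times$ of odd order there are an ideal $I_\chi$ with $I_\chi^{\delta_1}=0$ and an $nd$-dimensional determinant $D_\chi$ of $G_{F,S_\chi}$ over $A/I_\chi$ satisfying (4.2).*

*Then there are an ideal $J$ with $J^{2\delta_1}=0$ and an $n$-dimensional determinant $D$ of $G_{E,S}$ over $A/J$ with $D(1-X\,\mathrm{Frob}_w)=P_w(X)$ for all $w\nmid S$.*

*Proof.* Treating each local factor separately, we may assume that $A$ is local. Its residue field is $k$.

**Step 0: notation.** Let $\mathcal P_j$ be the finite set of polynomials in $1+XA_0[X]$ of degree $j$ with unit leading coefficient. For $Q\in\mathcal P_j$, the element $X$ is a unit of the finite ring $A_0[X]/(Q)$. So there is $m_0\geq1$ such that every element of $\mathcal P_n\cup\mathcal P_{nd}$ divides $1-X^{m_0}$. Put
$$b=|\mathcal P_n|^d,\qquad L=(d^2+1)^{nd}.$$
Call a prime $\ell$ *large* if $\ell>\max(p,d,m_0,b^L)$. This bound does not depend on $\chi$. From now on, $\chi$ takes values in $\mu_\ell\subset k^\times$ for a large prime $\ell$.

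Put $\Gamma=G_F$, $\Delta=G_E$ and $\Omega=\Gamma/\Delta$, with base point $o$. Let $N$ be the kernel of the action of $\Gamma$ on $\Omega$. For $\tau=s\Delta$ and $z\in N$, put $\chi_\tau(z)=\chi(s^{-1}zs)$. Call $\chi$ *generic* if
$$\chi_\Omega=(\chi_\tau)_\tau:N\to\mu_\ell^\Omega$$
is surjective. The kernel $N_1$ of $\chi_\Omega$ is normal in $\Gamma$.

Let $g\in\Gamma$, and let $O\subset\Omega$ be a $g$-orbit of size $f$. Choose $s\Delta\in O$ and put $g_O=s^{-1}g^fs\in\Delta$. This element is well defined up to conjugacy in $\Delta$. Let $\xi_O(g)\in\mu_\ell$ be the unique $f$-th root of $\chi(g_O)$. Expanding $(gz)^f$ gives
$$\xi_O(gz)^f=\xi_O(g)^f\prod_{\tau\in O}\chi_\tau(z)\qquad(z\in N).\tag{5.1}$$
Call $g$ *$\chi$-regular* if the $\xi_O(g)$ are pairwise distinct.

If $g=\mathrm{Frob}_v$, the orbits correspond to the places $w\mid v$, with $|O|=f_w$ and $g_O=\mathrm{Frob}_w$. By (4.2) and Chebotarev's theorem, for every $g\in\Gamma$ there are $Q_O\in\mathcal P_n$ with
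$$D_\chi(1-Xg)=\prod_OQ_O\big((\xi_O(g)X)^{|O|}\big).\tag{5.2}$$
By (5.1), it follows that $D_\chi(1-Xg)$ *takes at most $b$ values on each coset of $N_1$.*

**Step 1: there are enough characters.** *Let $\ell$ be large, and let $\Sigma$ be a finite set of primes disjoint from $S$. There is a generic $\chi:\Delta\to\mu_\ell$, unramified above $\Sigma$, such that $\mathrm{Frob}_v$ is $\chi$-regular for all $v$ above $\Sigma$.*

Since $\ell$ is odd, the Grunwald–Wang theorem [AT, Chapter X] lets us prescribe $\chi$ at finitely many places. For each $v$ above $\Sigma$, choose distinct $\xi_w\in\mu_\ell$ for $w\mid v$. Prescribe at $w$ the unramified character with $\chi(\mathrm{Frob}_w)=\xi_w^{f_w}$.

Choose also a place $v_1\nmid S\cup\Sigma$ that splits completely in $E$. Prescribe a nontrivial unramified character at one place above $v_1$, and the trivial character at the others. Then $\chi_\Omega(\mathrm{Frob}_{v_1})$ generates one factor of $\mu_\ell^\Omega$. The image of $\chi_\Omega$ is stable under the transitive permutation action of $\Gamma$, so $\chi$ is generic.

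**Step 2: idempotents.** In Steps 2–5 we fix a generic $\chi$. Let $R=(A/I_\chi)[\Gamma]/\ker D_\chi$. A bar denotes the image of a subgroup of $\Gamma$ in $R^\times\times\Gamma/N_1$. The group $\bar\Gamma$ is a finite quotient of $G_{F,S_\chi}$.

For $h\in N_1$, formula (5.2) shows that $D_\chi(1-Xh)$ is the image of an element of $\mathcal P_{nd}$. By (D3), $h^{m_0}=1$ in $R$. So no large prime divides $|\bar N_1|$. A Sylow $\ell$-subgroup $Z$ of $\bar N$ therefore maps isomorphically onto $\mu_\ell^\Omega$.

For each character $\eta:Z\to k^\times$, let $e_\eta\in R$ be the image of the corresponding idempotent of $k[Z]$. By (D4),
$$D_\chi(1-Xz)=\prod_\eta(1-\eta(z)X)^{r(e_\eta)}\qquad(z\in Z).$$
Compare this with (5.2) over the residue field. There the reciprocal roots are of the form $\lambda\chi_\tau(z)$ with $\lambda^{m_0}=1$, and there are $n$ of them for each $\tau$. They must lie in $\mu_\ell$, so every $\lambda$ equals $1$.

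The $\chi_\tau$ are distinct characters of $Z$. By Brauer–Nesbitt, $r(e_\eta)=n$ if $\eta$ is one of them, and $r(e_\eta)=0$ otherwise. In the second case $e_\eta$ has characteristic polynomial $Y^{nd}$, so $e_\eta=0$ by (D3). Writing $e_\tau=e_{\chi_\tau}$, we obtain orthogonal idempotents with
$$1=\sum_{\tau\in\Omega}e_\tau,\qquad r(e_\tau)=n,\qquad ze_\tau=e_\tau z=\chi_\tau(z)e_\tau\quad(z\in Z).$$

**Step 3: $Z$ is normal in $\bar\Gamma$.** Fix $z\in Z$, $h\in\bar N_1$ and $g\in\bar\Gamma$. For $j\in\mathbf Z$ put
$$s_j=D_\chi(1-Xz^jhz^{-j}g)=D_\chi\Big(1-X\sum_{\tau,\tau'}\big(\chi_\tau(z)/\chi_{\tau'}(z)\big)^j\,e_\tau he_{\tau'}g\Big).$$
The expression $D_\chi(1-X\sum t_{\tau\tau'}e_\tau he_{\tau'}g)$ is a polynomial of degree at most $nd$ in the $d^2$ variables $t_{\tau\tau'}$. So $(s_j)$ is a sum of at most $L$ geometric progressions, and it satisfies a monic linear recurrence of order $L$.

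The elements $z^jhz^{-j}g$ lie in a single coset of $\bar N_1$, so $(s_j)$ takes at most $b$ values. Hence two of the blocks $(s_j,\dots,s_{j+L-1})$ with $0\le j\le b^L$ coincide. By the recurrence, the sequence is eventually periodic with a period at most $b^L<\ell$. It also has the prime period $\ell$, so it is constant.

The equality $s_1=s_0$, for all $g$, shows that $u=zhz^{-1}h^{-1}$ satisfies $D_\chi(1-Xug)=D_\chi(1-Xg)$ for all $g$. The elements with this property form a normal subgroup, and $D_\chi$ factors through the quotient by (D2). So $u=1$ in $R$. Since $u\in\bar N_1$, we get $u=1$ in $\bar\Gamma$.

Thus $\bar N=\bar N_1\times Z$. The subgroup $Z$ is then characteristic in $\bar N$, hence normal in $\bar\Gamma$. It follows that
$$ge_\tau g^{-1}=e_{g\tau}\qquad(g\in\Gamma).$$

**Step 4: a candidate.** The group $\Delta$ commutes with $e_o$. So $u\mapsto\chi(u)^{-1}ue_o$ is a homomorphism $\Delta\to(e_oRe_o)^\times$. By (D4) it defines an $n$-dimensional determinant $D^\flat_\chi$ of $\Delta$, with
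$$D_\chi^\flat(1-Xu)=D_\chi(1-X\chi(u)^{-1}ue_o).$$
It factors through $\bar\Delta/Z$. This group has order $|\bar N_1|\,[\Delta:N]$, which is divisible by no large prime. We claim that for all $g\in\Gamma$,
$$D_\chi(1-Xg)=\prod_OD^\flat_\chi\big(1-(\xi_O(g)X)^{|O|}g_O\big).\tag{5.3}$$

Put $e_O=\sum_{\tau\in O}e_\tau$. These idempotents commute with $g$, so $1-Xg=\prod_O(1-Xge_O)$. Fix an orbit $O$ of size $f$ and $\tau=s\Delta\in O$. Put $e_j=e_{g^j\tau}$ and $x=Xge_O$, so that $xe_j=e_{j+1}x$. Let $y=x(e_1+\dots+e_{f-1})$. Direct multiplication gives
$$1-y=(1-xe_1)\cdots(1-xe_{f-1}),\qquad 1-x=(1-y)\big(1-(x+x^2+\dots+x^f)e_0\big).$$
By (D1), $D_\chi(1-te)=D_\chi(1-ete)$ for every $t\in R[X]$ and every idempotent $e$. So $D_\chi(1-y)=1$, and
$$D_\chi(1-x)=D_\chi(1-X^fg^fe_\tau)=D_\chi(1-X^fg_Oe_o).$$
The last equality is conjugation by $s$. This proves (5.3).

**Step 5: regular places.** *If $v\nmid S_\chi$ and $\mathrm{Frob}_v$ is $\chi$-regular, then $D^\flat_\chi(1-X\,\mathrm{Frob}_w)=P_w(X)$ over $A/I_\chi$ for every $w\mid v$.*

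Write $P_w^\flat(X)$ for the left side, and write $\xi_w$ for the root of unity attached to the orbit of $w$. Put $\Phi_w=P_w((\xi_wX)^{f_w})$ and $\Phi^\flat_w=P^\flat_w((\xi_wX)^{f_w})$. By (4.2) and (5.3),
$$\prod_{w\mid v}\Phi_w=\prod_{w\mid v}\Phi_w^\flat .$$
Over the residue field, the reciprocal roots of $P_w$ and $P_w^\flat$ have order prime to $\ell$, by the choice of $m_0$ and by Step 4. So all the reciprocal roots of $\Phi_w$ and $\Phi_w^\flat$ have $\ell$-primary part $\xi_w$.

The $\xi_w$ are distinct and the maximal ideal of $A$ is nilpotent. Hence $\Phi_w$ and $\Phi^\flat_{w'}$ generate the unit ideal for $w\ne w'$, and so $\Phi_w$ divides $\Phi^\flat_w$. The two have the same degree, unit leading coefficients and constant term $1$, so they are equal. Comparing coefficients gives $P_w=P_w^\flat$.

**Step 6: independence of $\chi$.** *If $\chi$ and $\chi'$ are generic, for distinct large primes $\ell$ and $\ell'$, then $D_\chi^\flat=D^\flat_{\chi'}$ over $A/(I_\chi+I_{\chi'})$.*

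Let $N_0\subset N$ be the intersection of the preimages of the two groups $Z$. Both determinants factor through $\Delta/N_0$, and $[N:N_0]$ is prime to $\ell\ell'$. So $N_0$ surjects onto $\mu_\ell^\Omega$ and onto $\mu_{\ell'}^\Omega$. These groups have coprime orders, so $N_0$ surjects onto their product.

Let $u\in\Delta$. By (5.1) there is $z\in N_0$ such that $uz$ is both $\chi$-regular and $\chi'$-regular. By Chebotarev's theorem, some Frobenius element at a place $v\nmid S_\chi\cup S_{\chi'}$ has the same image as $uz$ in both groups $\bar\Gamma$. It fixes $o$, so it is a Frobenius element at a place $w\mid v$ with $f_w=1$. By Step 5, both $D^\flat_\chi(1-Xu)$ and $D^\flat_{\chi'}(1-Xu)$ are images of $P_w(X)$. Now apply (D2).

**Step 7: all places.** Fix a generic $\chi$. Let $J\supset I_\chi$ be the ideal of $A$ whose image in $A/I_\chi$ is generated by the coefficients of all the polynomials
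$$D_\chi^\flat(1-X\phi)-P_w(X),\qquad D_\chi^\flat(1-X\iota u)-D^\flat_\chi(1-Xu).$$
Here $w\nmid S$, the element $\phi$ is any Frobenius element above $w$, the element $\iota$ is any inertia element above $w$, and $u\in\Delta$. By (D2), the reduction of $D^\flat_\chi$ modulo $J$ is a determinant of $G_{E,S}$ with the required Frobenius polynomials.

Since $A$ is Noetherian, finitely many of these coefficients suffice to generate $J/I_\chi$. They involve only places above a finite set $\Sigma$ of primes disjoint from $S$. Choose $\chi'$ by Step 1, for this $\Sigma$ and a large prime $\ell'\ne\ell$.

Then $D^\flat_{\chi'}$ is unramified above $\Sigma$, and it has the correct Frobenius polynomials there by Step 5. Step 6 now gives $J\subset I_\chi+I_{\chi'}$. Hence $J^{2\delta_1}=0$. ∎

## 6. Proofs of Theorems A and B

**Theorem 6.1.** *If a number field $F$ has property (R) and $\alpha^p\in F$, then $F(\alpha)$ has property (R).*

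*Proof.* We may assume $\alpha\notin F$. Let $U$, $M$ and $A$ be as in Proposition 4.2. The weight $M$ factors through a finite group, so it is defined over a finite field. Hence the $T_{w,i}$ generate a finite subring $A_0\subset A$, in which each $T_{w,n}$ is a unit. Proposition 4.2 supplies the hypothesis of Theorem 5.1. We may take $\delta(F(\alpha),n)=2\delta_1$. ∎

*Proof of Theorem B.* Start from Theorem 2.2 and apply Theorem 6.1 along the tower. The resulting exponent is bounded in terms of $n$ and the degrees $[F_i:\mathbf Q]$. After removing repeated fields, there are only finitely many possible sequences of degrees for a given $[E:\mathbf Q]$. ∎

*Proof of Theorem A.* By Lemma 2.1 we may assume that $K$ is neat and $M=k$. Then $\theta$ factors through $A$ and kills the nilpotent ideal $J$. By (D5), the determinant $\theta\circ D$ gives $\rho_\theta$.

For the assertion about $c$, let $p$ be odd. We induct on the length of the tower, for all $n$ at once. If $E$ has a real place, then $F_0$ is totally real. Over $F_0$ the assertion is the theorem of Caraiani–Le Hung for torsion classes [CL].

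Let $E=F(\alpha)\neq F$ be the last step, and let $w$ be a real place above the place $v$ of $F$. If $a=\alpha^p$ were a $p$-th power in $F$, then $E=F(\zeta_p)$ would be totally complex. So $x^p-a$ is irreducible, and above $v$ there are the real place $w$ and $(p-1)/2$ complex places.

By Proposition 4.2, $\theta\circ\mathrm{Br}$ occurs for $\mathrm{GL}_{np}/F$. By (4.1), Chebotarev and Brauer–Nesbitt, its Galois representation is $(\mathrm{Ind}_E^F\rho_\theta)^{\mathrm{ss}}$. The restriction of this representation to $\langle c_v\rangle$ is the sum of $\rho_\theta|_{\langle c_w\rangle}$ and $n(p-1)/2$ regular representations. So the difference of the two multiplicities is the same over $E$ as over $F$. ∎

## 7. Inner forms

We now use Smith theory for base change, as in [TV] and [F]. We then descend by a patching argument of the kind found in [So].

**Lemma 7.1.** *Let $E_1/E_0$ be a cyclic extension of number fields of degree $p$. Let $C$ be a central simple $E_0$-algebra, and put $B=C\otimes_{E_0}E_1$. Let $\theta$ occur for $C^\times$ at an $S$-level, in some weight. Let $S_1$ be the union of $S$ and the primes ramified in $E_1$. Then some eigensystem $\theta_1$ occurs for $B^\times$ at a neat $S_1$-level and satisfies*
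$$\theta_1(P_w)=\theta(P_v)$$
*whenever $v\nmid S_1$ splits in $E_1$ and $w\mid v$.*

*Proof.* Let $\sigma$ generate $\mathrm{Gal}(E_1/E_0)$, acting on the second factor of $B$. It commutes with the tensor product of a positive involution of $C_{\mathbf R}$ and complex conjugation on $E_{1,\mathbf R}$.

Choose a maximal order $\mathcal O_C$. We may assume that the given level lies in $\hat{\mathcal O}_C^\times$. Let $K$ be the principal congruence subgroup of level $h$ for the order $\mathcal O_C\otimes\mathcal O_{E_1}$, where $h$ is a high power of the product of the primes in $S_1$. Then $U=K^\sigma$ is the principal congruence subgroup of level $h$ for $\mathcal O_C$, and $\theta(\mathfrak a_U)=0$ by Lemma 2.1. Condition (3.1) is Galois descent of lattices along an unramified extension.

For $t\in\mathbb T_B^{S_1}$ put $\mathrm{Nm}(t)=t\cdot\sigma t\cdots\sigma^{p-1}t$. This map is multiplicative. It is additive modulo the image of $1+\sigma+\dots+\sigma^{p-1}$, because the mixed terms of $\mathrm{Nm}(t+t')$ form free $\sigma$-orbits. This is the Tate diagonal of [F, §5.6].

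The map $\mathrm{Br}$ kills the image of $1+\sigma+\dots+\sigma^{p-1}$, so $\theta\circ\mathrm{Br}\circ\mathrm{Nm}$ is a ring homomorphism. Restrict it to the $\mathbf F_p$-valued functions, and let $\theta_1$ be the $k$-linear extension of this restriction.

The ideal $\mathfrak a_K$ is spanned by $\mathbf F_p$-valued functions $t$. For these, $\mathrm{Nm}(t)\in\mathfrak a_K^\sigma$, so Proposition 3.1 gives $\theta_1(t)=0$. Thus $\theta_1$ occurs in $H^*(X_K,k)$.

If $v$ splits, then $B_v=C_v^{\,p}$, and $\mathrm{Nm}(T_{w,i})$ is the external product of $p$ copies of $T_{v,i}$. Its restriction to the diagonal is $T_{v,i}$. Since $q_w=q_v$, the formula follows. ∎

*Proof of Theorem C.* Let $\theta$ be the given eigensystem. Call a field $L$ *admissible* if $L/\mathbf Q$ is cyclic of $p$-power degree and $EL$ splits $C$.

**(a)** *Given a finite Galois extension $E'/\mathbf Q$ and a prime $r\notin S$, there is an admissible $L$ with $L\cap E'=\mathbf Q$ in which $r$ splits completely.*

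By Grunwald–Wang [AT, Chapter X], finitely many local characters of $p$-power order are the components of a global character of $p$-power order. In the special case the order may double, which is harmless because then $p=2$. Prescribe:

- an unramified character of large order $p^j$ at each prime in $S$;
- the sign character at infinity, if $p=2$;
- the trivial character at $r$;
- for each cyclic subfield of $E'$ of degree $p$ over $\mathbf Q$, the trivial character at one prime outside $S$ that is inert in that subfield.

Let $L$ be the field cut out by the global character. For large $j$, the first two conditions kill all local invariants of $C$ over $EL$, so $EL$ splits $C$. The last condition forces $L\cap E'=\mathbf Q$.

**(b)** Let $L$ be admissible. The field $F_0L$ is totally real or CM, so $EL$ is $p$-radical. Apply Lemma 7.1 along $EL/E$, and then Theorem A over $EL$. We obtain a continuous semisimple $\rho_L:G_{EL}\to\mathrm{GL}_n(k)$ with the following property. If $r\notin S$ splits completely in $L$ and $w\mid r$ is a place of $E$, then $\rho_L$ is unramified above $w$, with Frobenius polynomial $\theta(P_w)$.

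**(c)** Fix an admissible $L_1$. Fix a finite Galois extension $E'/\mathbf Q$ containing $EL_1$ such that $\rho_{L_1}$ is trivial on $G_{E'}$. By (b), $\theta(P_w)=(1-X)^n$ whenever $w\nmid S$ lies over a prime that splits completely in $E'$.

Let $L$ be admissible with $L\cap E'=\mathbf Q$. By (b) and Chebotarev's theorem, $\rho_L|_{G_{E'L}}$ is unipotent. It is semisimple by Clifford's theorem, so it is trivial. Thus $\rho_L$ defines a semisimple representation $\rho'_L$ of
$$\mathrm{Gal}(E'L/EL)\cong\mathrm{Gal}(E'/E).$$
If $w\nmid S$ lies over a prime that splits completely in $L$, this isomorphism matches the decomposition and inertia groups above $w$. So $\rho'_L$ is unramified at $w$ and satisfies (1.1) there.

**(d)** Fix an admissible $L_2$ with $L_2\cap E'=\mathbf Q$, and put $\rho=\rho'_{L_2}$. Let $r\notin S$ be any prime. By (a), choose an admissible $L_3$ with $L_3\cap E'L_2=\mathbf Q$ in which $r$ splits completely.

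The fields $E'$, $L_2$ and $L_3$ are linearly disjoint over $\mathbf Q$. So every element of $\mathrm{Gal}(E'/E)$ is a Frobenius element at some $w\nmid S$ lying over a prime that splits completely in $L_2L_3$. By (c) and Brauer–Nesbitt, $\rho\cong\rho'_{L_3}$. Hence $\rho$ is unramified and satisfies (1.1) at every $w\mid r$. ∎
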